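# Breaking the square-root barrier for sign rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** Since Forster's theorem, the best lower bound on the sign rank of an explicit $N\times N$ sign matrix has been of order $\sqrt N$. We give an explicit matrix of sign rank $\Omega(N^{13/24}/\log^2N)$. The proof rests on a local form of Forster's theorem: if the spectral bound is nearly tight, then some small submatrix is far from pseudorandom.

We also show that the classical examples cannot pass the barrier. The Sylvester–Hadamard matrix has sign rank $\Theta(\sqrt N)$. The projective plane over a prime field has sign rank $\Theta(N^{1/4})$, which answers a question of Alon, Moran and Yehudayoff for these planes. Finally, for every $\varepsilon>0$ we give explicit $n\times \mathrm{poly}(n)$ matrices of sign rank $\Omega(n^{1-\varepsilon})$.

## 1. Introduction

The *sign rank* $\operatorname{sr}(S)$ of a $\pm1$ matrix $S$ is the least rank of a real matrix $B$ with $S_{xy}B_{xy}>0$ for all $x,y$. Its binary logarithm equals the unbounded-error communication complexity of $S$, up to an additive constant [PaSi].

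We write $\|M\|$ for the spectral norm and $\|M\|_{S_q}$ for the $\ell_q$ norm of the singular values. The submatrix with rows $X$ and columns $Y$ is $M_{X,Y}$. The notation $f\ll g$ means $f\le Cg$ for an absolute constant $C$.

### 1.1 Previous results

Almost all $N\times N$ sign matrices have sign rank $\Omega(N)$, by a counting argument of Alon, Frankl and Rödl [AFR]. For explicit matrices, the strongest known bound is Forster's [For]:
$$\operatorname{sr}(S)\ge N/\|S\|. \tag{1}$$
It gives $\sqrt N$ for Hadamard matrices. It never gives more, because $\|S\|\ge\sqrt N$.

The other known methods give at most polylogarithmic bounds in $N$. These are VC dimension and monochromatic rectangles (see [HHPTZ, BHKR]), and the topological index [FHV, FHMNV].

Alon, Moran and Yehudayoff [AMY] point to three gaps.

1. No explicit matrix is known to have sign rank significantly above $\sqrt N$. Bhangale and Kopparty [BK] ask even for $\omega(\sqrt N)$.
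2. The sign rank of Hadamard matrices is not understood. For the Sylvester matrix, the upper bounds we know of come from tensor powers of small cases. They are $O(N^{\log_43})$ [FS, AMY] and, from the value $5$ at order $8$ [Zha], $O(N^{\log_85})$. Both exponents exceed $0.77$.
3. The sign rank of a projective plane with $N$ points is only known to lie between $\Omega(N^{1/4})$ and $O(N^{1/2})$.

### 1.2 New results

Let $p\equiv3\pmod 4$ be prime and $N=p^2$. For $x,y\in\mathbb F_p^2$ put
$$F(x,y)=x_1y_1+x_2y_2+(x_1^2+x_2^2)(y_1^2+y_2^2).$$
This is the polynomial behind one of Bourgain's two-source extractors [Bou]. Represent its value in $\{0,\dots,p-1\}$, and define the $N\times N$ matrix
$$\Phi_{xy}=(-1)^{F(x,y)}.$$

**Theorem 1.** $\operatorname{sr}(\Phi)\gg N^{13/24}/\log^2N$.

Padding gives such a matrix for every $N$, constructible in time $\mathrm{poly}(N)$. Given $p$, each entry is computable in time $\mathrm{polylog}(N)$. Thus there is an explicit function on $n+n$ bits with unbounded-error communication complexity at least $\frac{13}{24}n-O(\log n)$. The previous bound was $\frac12n-O(1)$.

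The main new tool applies to every square sign matrix.

**Theorem 2 (local Forster theorem).** Let $S$ be an $N\times N$ sign matrix and let $\Lambda\ge\|S\|$. Put
$$K=N/\operatorname{sr}(S),\qquad \Delta=\Lambda/K,\qquad J=5+2\log_2\Delta .$$
Then $\Delta\ge1$, and there are nonempty sets $X$ of rows and $Y$ of columns such that
$$|X|\le256K\Delta^4,\qquad |Y|\le5K\Delta^2,\qquad \|S_{X,Y}\|_{S_4}^4\ge\frac{K^3|X|}{2^{12}J^2}.$$

For $\Lambda=\|S\|$, the parameter $\Delta$ is the slack in (1). If $\Delta=O(1)$, the theorem finds a $\Theta(K)\times\Theta(K)$ submatrix that has constant correlation with a rank-one matrix. For $K$ near $\sqrt N$ the spectrum of $S$ cannot rule this out, but for $\Phi$ incidence geometry can.

Information beyond the spectrum is necessary, because the spectral method is tight on its standard examples.

**Theorem 3.**

(a) The Sylvester–Hadamard matrix $H=((-1)^{x\cdot y})_{x,y\in\mathbb F_2^n}$ satisfies
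$$2^{n/2}\le \operatorname{sr}(H)\le2^{\lfloor n/2\rfloor}+2^{\lceil n/2\rceil}-1 .$$
Hence inner product mod 2 has unbounded-error communication complexity $n/2\pm O(1)$.

(b) For fixed $d\ge2$ and prime $p$, the signed point–hyperplane incidence matrix of $\mathrm{PG}(d,p)$ has sign rank $\Theta_d(p^{(d-1)/2})$. For the plane $\mathrm{PG}(2,p)$ with $N$ points, this is $\Theta(N^{1/4})$.

The lower bounds in Theorem 3 are due to [For] and to [FKLMSS, AMY]. The upper bounds are new.

For a matrix with $n$ rows, the spectral method gives at most $\sqrt n$ however many columns there are. With polynomially many columns we come close to the trivial upper bound $n$.

**Theorem 4.** Let $S$ be a sign matrix with $n\ge 2k$ rows. Suppose the entries of a uniformly random column are unbiased and $2k$-wise independent. Then
$$\operatorname{sr}(S)\ge \tfrac1k\,n^{k/(k+1)}.$$
For $n=2^m-1$ there are explicit such matrices with $(n+1)^k$ columns.

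## 2. Results we use

**Fact A** (Forster [For]). Let $S$ be a sign matrix with $n$ rows and sign rank $r$. There are unit vectors $u_x,v_y\in\mathbb R^r$ such that $S_{xy}\langle u_x,v_y\rangle>0$ for all $x,y$, and
$$\sum_xu_xu_x^{\mathsf T}=\frac nr I .$$

**Fact B** (Lewko [Lew, Theorem 1]; see also Miao and Xie [MX]). Any $m$ points and $n$ lines in $\mathbb F_p^2$ determine at most $3(mn)^{2/3}+m+n+2mn/p$ incidences.

Fact B is recent, and only the value of our exponent depends on it. Remark 9 passes $\sqrt N$ by a polynomial factor using an incidence estimate from 2018.

**Fact C** (Adolphson and Sperber [AS]; in this form, Fu [Fu, 0.1]). Let $g$ be a Laurent polynomial in $n$ variables over a finite field $k$. Let $\Pi$ be the convex hull of the origin and the exponent vectors of $g$, and assume $\dim\Pi=n$. For a face $\tau$ of $\Pi$, let $g_\tau$ be the part of $g$ supported on $\tau$. Assume that whenever $0\notin\tau$, the partial derivatives of $g_\tau$ have no common zero in $(\bar k^*)^n$.

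Let $\mathcal K$ be a Kummer sheaf and $\mathcal L$ the Artin–Schreier sheaf of a nontrivial additive character. Then $H^j_c(\mathbb G^n_{m,\bar k},\mathcal K\otimes g^*\mathcal L)$ vanishes for $j\ne n$, and has dimension $n!\operatorname{vol}(\Pi)$ for $j=n$.

Fact C is used only to bound one character sum, in Lemma 6. We also use three standard Hölder inequalities, in which $\langle M,W\rangle=\sum_{x,y} M_{xy}W_{xy}$:
$$|\langle M,W\rangle|\le\|M\|_{S_4}\|W\|_{S_{4/3}},\qquad \|W\|_{S_{4/3}}^2\le\|W\|_{S_1}\|W\|_{S_2},\qquad \|UV\|_{S_1}\le\|U\|_{S_2}\|V\|_{S_2}. \tag{2}$$

## 3. The local Forster theorem

If (1) is nearly tight, then most columns of a representing matrix in Forster's position are nearly sparse. A sparse matrix of low rank must have clusters of large entries. We find a cluster around a single row and test $S$ against it.

**Proof of Theorem 2.** Take the vectors from Fact A and put $B_{xy}=\langle u_x,v_y\rangle$. Then $K\ge1$, $|B_{xy}|\le1$ and $S_{xy}B_{xy}=|B_{xy}|$. For all vectors $z,z'$,
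$$\sum_x\langle z,u_x\rangle\langle u_x,z'\rangle=K\langle z,z'\rangle. \tag{3}$$
In particular, $\sum_xB_{xy}^2=K$ for every $y$.

*Step 1: choosing the columns.* Let $U$ and $V$ be the matrices with rows $u_x$ and $v_y$. Then
$$\sum_{x,y}|B_{xy}|=\langle U,SV\rangle\le\|U\|_{S_2}\,\|S\|\,\|V\|_{S_2}\le\Lambda N .$$
The left side is at least $\sum_{x,y} B_{xy}^2=KN$, so $\Delta\ge1$. Up to this point the argument is Forster's.

By Markov's inequality, the set
$$Y_0=\Big\{y:\sum_x|B_{xy}|\le2\Lambda\Big\}$$
has at least $N/2$ elements. Put $\beta=1/(4\Delta)$. For $y\in Y_0$, the entries with $|B_{xy}|<\beta$ contribute at most $2\Lambda\beta=K/2$ to $\sum_xB_{xy}^2$. The remaining entries therefore contribute at least $K/2$.

Sum over $y\in Y_0$ and average over the $N$ rows. We obtain a row $x_0$ whose entries $b_y=B_{x_0y}$ satisfy
$$\sum_{y\in Y_0,\ |b_y|\ge\beta}b_y^2\ge K/4 .$$
Let $Y$ be a minimal subset of $\{y\in Y_0:|b_y|\ge\beta\}$ for which
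$$w:=\Big(\sum_{y\in Y}b_y^2\Big)^{1/2}\ge \frac{\sqrt K}2 .$$
By minimality, $(|Y|-1)\beta^2<K/4$. Hence $|Y|<4K\Delta^2+1\le5K\Delta^2$.

*Step 2: choosing the rows.* Put $a_x=\langle u_{x_0},u_x\rangle$. By (3),
$$\sum_xa_x^2=K,\qquad \sum_xa_xB_{xy}=Kb_y .$$
Let $\gamma=1/(16\Delta^2)$. For $y\in Y$,
$$\sum_{x:\,|a_x|<\gamma}|a_x||B_{xy}|\le2\Lambda\gamma=\frac{K\beta}2\le\frac{K|b_y|}2 .$$
It follows that $\sum_{x:|a_x|\ge\gamma}|a_x||B_{xy}|\ge K|b_y|/2$. Multiplying by $|b_y|$ and summing over $Y$ gives
$$\sum_{x:\,|a_x|\ge\gamma}\ \sum_{y\in Y}|a_x|\,|b_y|\,|B_{xy}|\ge\frac{Kw^2}2. \tag{4}$$

Split the rows in this sum into the sets
$$X_j=\{x:\ |a_x|\ge\gamma,\ \ 2^{-j-1}<|a_x|\le2^{-j}\},\qquad j\ge0 .$$
At most $1+\log_2(1/\gamma)=J$ of these are nonempty, and we keep only those. Since $\sum_x a_x^2=K$,
$$|X_j|\le K/\gamma^2=256K\Delta^4,\qquad \sum_j4^{-j}|X_j|\le4K. \tag{5}$$

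*Step 3: testing $S$ on the cluster.* Let $W_j$ be the $X_j\times Y$ matrix with entries $|b_y|B_{xy}$. It is the product of the matrix with rows $u_x$ and the matrix with columns $|b_y|v_y$. So $\|W_j\|_{S_1}\le w|X_j|^{1/2}$ by (2). Also
$$\|W_j\|_{S_2}^2\le\sum_{y\in Y}b_y^2\sum_xB_{xy}^2=Kw^2 .$$
Hence $\|W_j\|_{S_{4/3}}\le w(K|X_j|)^{1/4}$.

Let $\mu=\max_j\|S_{X_j,Y}\|_{S_4}^4/|X_j|$. Since $W_j$ has the same signs as $S_{X_j,Y}$,
$$\sum_{x\in X_j}\sum_{y\in Y}|b_y||B_{xy}|=\langle S_{X_j,Y},W_j\rangle\le(\mu K)^{1/4}\,w\,|X_j|^{1/2}.$$
Insert this into (4), and use Cauchy–Schwarz and (5):
$$\frac{Kw^2}2\le(\mu K)^{1/4}w\sum_j2^{-j}|X_j|^{1/2}\le2(\mu K)^{1/4}w\sqrt{JK}.$$
As $w\ge\sqrt K/2$, we get $\mu^{1/4}\ge K^{3/4}/(8\sqrt J)$. Take $X$ to be a set $X_j$ attaining $\mu$. ∎

For later use, we write the two size bounds as
$$m_X=\frac{256\Lambda^4}{K^3},\qquad m_Y=\frac{5\Lambda^2}K. \tag{6}$$
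Both are at least $\Lambda$, because $K\le\Lambda$.

Theorem 2 shows that every two-source extractor with exponentially small error, at an entropy rate below $1/2$, beats Forster's bound by a polynomial factor.

**Corollary 5.** Let $S$ be an $N\times N$ sign matrix with $N\ge2$, and let $0<\delta<1/2$. Suppose that
$$\Big|\sum_{x\in X,\,y\in Y}S_{xy}\Big|\le N^{-\delta}|X||Y|\qquad\text{whenever }|X|,|Y|\ge N^{1/2-\delta}.$$
Then
$$\operatorname{sr}(S)\gg\frac N{\|S\|}\cdot\frac{N^{\delta/8}}{(\log N)^{1/4}}.$$

*Proof.* Apply Theorem 2 with $\Lambda=\|S\|\in[\sqrt N,N]$, so that $J\ll\log N$. The sum of $S$ over any subrectangle of $X\times Y$ has absolute value at most $N^{-\delta}m_Xm_Y$. If both sides are at least $N^{1/2-\delta}$, this follows from the hypothesis. Otherwise it is trivial, since $m_X,m_Y\ge\sqrt N$.

Now expand
$$\|S_{X,Y}\|_{S_4}^4=\sum_{x'\in X,\,y'\in Y}S_{x'y'}\sum_{x\in X,\,y\in Y}S_{xy}S_{xy'}S_{x'y}.$$
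The inner sum splits into four subrectangle sums according to the signs $S_{xy'}$ and $S_{x'y}$. So the total is at most $4|X|N^{-\delta}m_Xm_Y^2$. Theorem 2 and (6) then give $K^8\ll N^{-\delta}\Lambda^8\log^2N$. ∎

## 4. The explicit matrix

We need a bound on $\|\Phi\|$ and a bound on the $S_4$ norms of its submatrices. Put $L=\ln p$ and $e(s)=\exp(2\pi \sqrt{-1}\,s/p)$. For $0\le t<p$, let $A_t$ be the matrix with entries $e(tF(x,y))$.

Fourier expansion of $s\mapsto(-1)^s$ on $\{0,\dots,p-1\}$ gives
$$\Phi=\sum_{t=0}^{p-1}c_tA_t,\qquad c_t=\frac{2}{p(1+e(-t))}.$$
Here $|c_t|=1/(p|\cos(\pi t/p)|)\le1/|p-2t|$. Thus
$$c_0=1/p,\qquad \sum_t|c_t|\ll L. \tag{7}$$

### 4.1 The spectral norm

**Lemma 6.** $\|\Phi\|\ll pL$.

*Proof.* We have $\|c_0A_0\|=p$. By (7), it suffices to show that $\|A_t\|\le4p$ for $t\ne0$.

Write $\mathbb F_{p^2}=\mathbb F_p(i)$ with $i^2=-1$. Identify the row $x$ with $x_1+ix_2$ and the column $y$ with $y_1-iy_2$. Then $F(x,y)=f(xy)$, where
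$$f(a+ib)=a+a^2+b^2.$$
The row $x=0$ and the column $y=0$ contribute at most $2p$ to the norm. The rest of $A_t$ is a function of the product $xy$ in the group $\mathbb F_{p^2}^*$. Its singular values are therefore the numbers $|\lambda_\psi|$, where $\psi$ ranges over the characters of this group and
$$\lambda_\psi=\sum_{(a,b)\ne(0,0)}\psi(a+ib)\,e\big(t(a+a^2+b^2)\big).$$

We show that $|\lambda_\psi|\le2p$ by the standard device of splitting the torus over an extension field (compare [FW]). Let $T$ be the two-dimensional torus $\{a^2+b^2\ne0\}$ over $\mathbb F_p$, so that $T(\mathbb F_p)=\mathbb F_{p^2}^*$. The Lang isogeny gives a rank-one lisse sheaf $\mathcal K_\psi$ on $T$ with trace function $\psi$ [De1]. The summand in $\lambda_\psi$ is the trace function of $\mathcal F=\mathcal K_\psi\otimes(tf)^*\mathcal L$, which is pure of weight $0$.

Over $\mathbb F_{p^2}$, the coordinates $z_1=a+ib$ and $z_2=a-ib$ identify $T$ with $\mathbb G_m^2$. The sheaf $\mathcal K_\psi$ becomes the Kummer sheaf of the character $\psi(z_1z_2^p)$, and the phase becomes
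$$g=t\big(\tfrac12z_1+\tfrac12z_2+z_1z_2\big).$$
Its polygon $\Pi$ is the unit square. The faces that avoid the origin are three vertices and two edges. For each of them, some partial derivative of $g_\tau$ is a nonzero monomial. So Fact C applies: the compactly supported cohomology of $\mathcal F$ over $\overline{\mathbb F}_p$ lies in degree $2$ and has dimension $2$.

By Deligne's theorem [De2, Théorème 3.3.1], the Frobenius eigenvalues on $H_c^2$ of a weight-$0$ sheaf over $\mathbb F_p$ have modulus at most $p$. The trace formula gives $|\lambda_\psi|\le2p$. ∎

### 4.2 Submatrices

Let $\phi(x)=(x_1,x_2,x_1^2+x_2^2)$, so that $F(x,y)=\phi(x)\cdot\phi(y)$. For $Z\subseteq\mathbb F_p^2$ define the additive energy
$$E(Z)=\#\{(x,y,z,w)\in Z^4:\ \phi(x)+\phi(y)=\phi(z)+\phi(w)\}.$$
The next lemma is the Cauchy–Schwarz step in the analysis of Bourgain's extractor.

**Lemma 7.** For all $X,Y\subseteq\mathbb F_p^2$,
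$$\|\Phi_{X,Y}\|_{S_4}^4\ll L^4p^{3/2}\sqrt{E(X)E(Y)}.$$

*Proof.* Let $\rho_X(h)$ count the pairs $x,x'\in X$ with $\phi(x)-\phi(x')=h$. Then $\sum_h\rho_X(h)^2=E(X)$. For $t\ne0$,
$$\|(A_t)_{X,Y}\|_{S_4}^4=\sum_{h,k\in\mathbb F_p^3}\rho_X(h)\rho_Y(k)\,e(t\,h\cdot k)\le p^{3/2}\sqrt{E(X)E(Y)},$$
because the matrix $(e(t\,h\cdot k))_{h,k}$ has norm $p^{3/2}$. For $t=0$,
$$\|(c_0A_0)_{X,Y}\|_{S_4}^4=\frac{|X|^2|Y|^2}{p^4}\le|X||Y|\le\sqrt{E(X)E(Y)} .$$
Now use the triangle inequality and (7). ∎

The next lemma combines Fact B with the right-angle counting argument of Pach and Sharir [PaSh], as in [RS, Lew]. We include the proof for completeness.

**Lemma 8.** If $|Z|=m$, then $E(Z)\ll m^2(L+m/p)$.

*Proof.* In a quadruple counted by $E(Z)$, we have $w=x+y-z$ and $(x-z)\cdot(y-z)=0$. At most $2m^2$ triples $(x,y,z)$ have $x=z$ or $y=z$.

For every other such triple, the line $\ell$ through $z,x$ is perpendicular to the line $\ell'$ through $z,y$. Write $n(\ell)=|\ell\cap Z|$. At the cost of a factor $2$, assume $n(\ell')\le n(\ell)$.

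Fix $\ell$. Since $-1$ is not a square, $\ell$ is not perpendicular to itself. So the perpendiculars to $\ell$ at distinct points are disjoint. There are therefore at most $\min(m,n(\ell)^2)$ choices for $(z,y)$, and at most $n(\ell)$ choices for $x$. Hence
$$E(Z)\le2m^2+2\sum_{\ell:\,n(\ell)\ge2}n(\ell)\min\big(m,n(\ell)^2\big).$$

Put $k_0=4+8m/p$. The lines with $n(\ell)<k_0$ contribute to the sum at most
$$2k_0\sum_\ell n(\ell)(n(\ell)-1)\le2k_0m^2.$$

For $k\ge k_0$, let $\nu_k$ be the number of lines with $n(\ell)\ge k$. Fact B gives
$$k\nu_k\le3(m\nu_k)^{2/3}+m+k\nu_k/4,$$
so $\nu_k\ll m^2/k^3+m/k$. The lines with $k\le n(\ell)<2k$ therefore contribute
$$\ll\frac{m^2}{k^3}\cdot k^3+\frac mk\cdot km\ll m^2 .$$
There are $O(L)$ such dyadic ranges, since $n(\ell)\le p$. ∎

### 4.3 Proof of Theorem 1

By Lemma 6, we may apply Theorem 2 to $\Phi$ with $\Lambda=CpL$, for an absolute constant $C\ge1$. Then $J\ll L$, and the bounds in (6) satisfy $m_X,m_Y\ge pL$. Lemma 8 therefore gives
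$$E(X)\ll |X|^2\,\frac{m_X}p,\qquad E(Y)\ll \frac{m_Y^3}p .$$
Comparing Theorem 2 with Lemma 7,
$$\frac{K^3|X|}{L^2}\ll\|\Phi_{X,Y}\|_{S_4}^4\ll L^4p^{1/2}|X|\,(m_Xm_Y^3)^{1/2}\ll L^4p^{1/2}|X|\,\frac{\Lambda^5}{K^3}.$$
Thus $K^6\ll p^{11/2}L^{11}$, and
$$\operatorname{sr}(\Phi)=\frac{p^2}K\gg\frac{p^{13/12}}{L^{11/6}}\gg\frac{N^{13/24}}{\log^2N}. \qquad\blacksquare$$

**Remark 9 (without Fact B).** Rudnev and Shkredov [RS, Section 4] proved that $E(Z)\ll|Z|^{17/7}$ for $Z\subseteq\mathbb F_p^2$ with $|Z|\le p^{26/21}$, where $p\equiv 3\pmod 4$.

If $K<p^{19/20}$, then already $\operatorname{sr}(\Phi)>N^{21/40}$. Otherwise $m_X,m_Y\le p^{26/21}$ for large $p$, and the same comparison gives
$$K^3\ll L^6p^{3/2}m_X^{3/14}m_Y^{17/14}.$$
By (6), this yields $K\ll p^{67/68}L^2$. In both cases $\operatorname{sr}(\Phi)\gg N^{1/2+1/136}/\log^2N$.

## 5. Where the spectral bound is tight

If a matrix is cut into an $a\times b$ grid of blocks of sign rank at most $\rho$, then its sign rank is clearly at most $ab\rho$. The product $ab$ can be replaced by a sum. The quadratic exponents in the proof are of the kind Strassen used for monomial degenerations of tensors [Str].

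**Lemma 10 (block lemma).** Partition the rows of $S$ into $R_0,\dots,R_{a-1}$ and the columns into $C_0,\dots,C_{b-1}$. If every block $S_{R_i,C_j}$ has sign rank at most $\rho$, then
$$\operatorname{sr}(S)\le(a+b-1)\rho .$$

*Proof.* For each block $(i,j)$, choose vectors $u_x^{(j)}\in\mathbb R^\rho$ for $x\in R_i$ and $v_y^{(i)}\in\mathbb R^\rho$ for $y\in C_j$, with
$$S_{xy}\langle u_x^{(j)},v_y^{(i)}\rangle>0.$$
A vector whose superscript is out of range is taken to be $0$. For $\epsilon>0$, $x\in R_i$ and $y\in C_j$, define vectors in $\mathbb R^{(a+b-1)\rho}$ by
$$U_x=\Big(\epsilon^{(k-2i)^2}u_x^{(k-i)}\Big)_{k=0}^{a+b-2},\qquad V_y=\Big(\epsilon^{(k-2j)^2}v_y^{(k-j)}\Big)_{k=0}^{a+b-2}.$$
Since $(k-2i)^2+(k-2j)^2=2(i-j)^2+2(k-i-j)^2$,
$$\epsilon^{-2(i-j)^2}\langle U_x,V_y\rangle=\sum_k\epsilon^{2(k-i-j)^2}\big\langle u_x^{(k-i)},v_y^{(k-j)}\big\rangle .$$
As $\epsilon\to0$, only the term $k=i+j$ survives, and it equals $\langle u_x^{(j)},v_y^{(i)}\rangle$. So for small enough $\epsilon$, every $\langle U_x,V_y\rangle$ has sign $S_{xy}$. ∎

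**Proof of Theorem 3(a).** Let $A$ be any sign matrix with $a$ rows, and $A'$ any sign matrix with $b$ columns. The entries of $A\otimes A'$ are $A_{xy}A'_{x'y'}$. Group the rows $(x,x')$ by $x$, and the columns $(y,y')$ by $y'$. Within a block, the entry is a function of $y$ times a function of $x'$, so the block has rank one. Lemma 10 gives
$$\operatorname{sr}(A\otimes A')\le a+b-1 .$$
The matrix $H$ is the tensor product of the Sylvester matrices of orders $2^{\lfloor n/2\rfloor}$ and $2^{\lceil n/2\rceil}$. This proves the upper bound. The lower bound is (1). ∎

**Lemma 11.** Let $p$ be prime and let $I\subseteq\{0,\dots,p-1\}$ be an interval. Let $\alpha_0,\dots,\alpha_d$ be $\mathbb F_p$-valued functions on the rows of a sign matrix $S$, and $\beta_0,\dots,\beta_d$ such functions on its columns. Suppose that $S_{xy}=1$ if and only if
$$\Big(\alpha_0(x)+\beta_0(y)+\sum_{k=1}^d\alpha_k(x)\beta_k(y)\Big)\bmod p\ \in I .$$
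Then $\operatorname{sr}(S)=O_d(p^{d/2})$.

*Proof.* Let $q=\lceil\sqrt p\rceil$. For $k\ge1$ write $\alpha_k=q\alpha_k'+\alpha_k''$ and $\beta_k=q\beta_k'+\beta_k''$, with all digits in $\{0,\dots,q-1\}$. Group the rows by $(\alpha'_k)_{k\ge1}$ and the columns by $(\beta'_k)_{k\ge1}$. There are at most $q^d$ groups on each side.

Within a block the high digits are constant. There the displayed expression is congruent modulo $p$ to the integer
$$T(x,y)=g(x)+h(y)+\sum_{k=1}^d\alpha_k''(x)\beta_k''(y),$$
for suitable functions $g,h$ with values in $\{0,\dots,p-1\}$. The matrix $T$ has real rank at most $d+2$. Since $(q-1)^2<p$, its entries lie in $[0,(d+2)p)$.

The integers in this range with residue in $I$ form at most $d+2$ intervals. So on the block, $S_{xy}=\operatorname{sign}P(T(x,y))$ for a real polynomial $P$ of degree at most $2d+4$. The matrix $(P(T(x,y)))$ has rank at most $\sum_{j=0}^{2d+4}(d+2)^j=O_d(1)$. Now apply Lemma 10. ∎

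**Proof of Theorem 3(b).** The lower bound $p^{(d-1)/2}$ is proved in [AMY].

For the upper bound, represent points and hyperplanes by nonzero vectors $x,y\in\mathbb F_p^{d+1}$, which are incident when $x\cdot y=0$. Scale $x$ so that its first nonzero coordinate, at position $i$, equals $1$. Scale $y$ so that its last nonzero coordinate, at position $j$, equals $1$. Group the rows by $i$ and the columns by $j$.

If $i\ge j$, then $x\cdot y$ is constant on the block. If $i<j$, then
$$x\cdot y=x_j+y_i+\sum_{i<k<j}x_ky_k ,$$
which involves at most $d-1$ products. By Lemma 11 with $I=\{0\}$, every block has sign rank $O_d(p^{(d-1)/2})$. There are only $(d+1)^2$ blocks. ∎

## 6. Rectangular matrices

**Proof of Theorem 4.** Take the vectors from Fact A and put $K=n/\operatorname{sr}(S)$, so that (3) holds. Let $P$ be the symmetric matrix with entries $\langle u_x,u_{x'}\rangle/K$. By (3), every row of $P$ has squared length $1/K$.

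Fix a column $y$. Let $s=(S_{xy})_x$ and $b=(\langle u_x,v_y\rangle)_x$. By (3), $Pb=b$ and $\|b\|_2^2=K$. Since $\|b\|_\infty\le1$, we have $\|b\|_1\ge K$. Hölder's inequality gives
$$\|b\|_1=\langle s,b\rangle=\langle Ps,b\rangle\le\|Ps\|_{2k}\,\|b\|_{2k/(2k-1)}\le\|Ps\|_{2k}\,\|b\|_1^{1-1/(2k)} .$$
Hence $K\le\|b\|_1\le\|Ps\|_{2k}^{2k}$ for every column $s$.

Now average over the columns. By $2k$-wise independence, the $2k$-th moment of $(Ps)_x$ is the same as for fully independent signs. By Khintchine's inequality, it is at most $(2k-1)!!\,K^{-k}\le(k/K)^k$. So $K\le n(k/K)^k$, which gives $K\le k\,n^{1/(k+1)}$, as required.

For the explicit example, take
$$S_{xy}=(-1)^{\operatorname{Tr}(y_1x+y_2x^3+\dots+y_kx^{2k-1})},\qquad x\in\mathbb F_{2^m}^*,\quad y\in\mathbb F_{2^m}^k .$$
Its columns form the dual BCH code, which is $2k$-wise independent [ABI]. ∎

## 7. What remains open

We do not obtain explicit square matrices of nearly linear sign rank, and $\Phi$ is not such a matrix. A residue $s$ is even exactly when $2^{-1}s\bmod p$ lies in $[0,(p-1)/2]$. So Lemma 11 with $d=3$ gives $\operatorname{sr}(\Phi)=O(N^{3/4})$.

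The question in [AMY] of whether some Hadamard matrices have linear sign rank remains open, although Theorem 3 rules out the Sylvester matrices. Corollary 5 would give a bound $N^{1/2+c}$ for any family of Hadamard matrices satisfying its hypothesis with a fixed $\delta$. The Paley graph conjecture predicts that the Paley matrices form such a family.

The proof of Theorem 3(b) uses that the field is prime. We do not know the sign rank of $\mathrm{PG}(2,2^m)$.

## References

[ABI] N. Alon, L. Babai, A. Itai. A fast and simple randomized parallel algorithm for the maximal independent set problem. *J. Algorithms* 7 (1986).

[AFR] N. Alon, P. Frankl, V. Rödl. Geometrical realization of set systems and probabilistic communication complexity. FOCS 1985.

[AMY] N. Alon, S. Moran, A. Yehudayoff. Sign rank versus VC dimension. COLT 2016; arXiv:1503.07648.

[AS] A. Adolphson, S. Sperber. Twisted exponential sums and Newton polyhedra. *J. Reine Angew. Math.* 443 (1993).

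[BHKR] R. Bindua, H. Hatami, H. Karimi, R. Robere. Lower bounds for approximate sign rank. arXiv:2605.01038.

[BK] A. Bhangale, S. Kopparty. The complexity of computing the minimum rank of a sign pattern matrix. arXiv:1503.04486.

[Bou] J. Bourgain. More on the sum-product phenomenon in prime fields and its applications. *Int. J. Number Theory* 1 (2005).

[De1] P. Deligne. Applications de la formule des traces aux sommes trigonométriques. In *SGA 4½*, Lecture Notes in Math. 569 (1977).

[De2] P. Deligne. La conjecture de Weil II. *Publ. Math. IHÉS* 52 (1980).

[FHMNV] F. Frick, K. Hosseini, E. Myzelev, A. Narnapatti, A. Vasileuski. Superpolynomial lower bounds for vertex numbers of real projective space triangulations via a topological Figiel–Lindenstrauss–Milman theorem. arXiv:2609.10402.

[FHV] F. Frick, K. Hosseini, A. Vasileuski. A $\mathbb Z_2$-topological framework for sign-rank lower bounds. arXiv:2604.01510.

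[FKLMSS] J. Forster, M. Krause, S. V. Lokam, R. Mubarakzjanov, N. Schmitt, H. U. Simon. Relations between communication complexity, linear arrangements, and computational complexity. FSTTCS 2001.

[For] J. Forster. A linear lower bound on the unbounded error probabilistic communication complexity. *J. Comput. Syst. Sci.* 65 (2002).

[FS] J. Forster, H. U. Simon. On the smallest possible dimension and the largest possible margin of linear arrangements representing given concept classes. *Theoret. Comput. Sci.* 350 (2006).

[Fu] L. Fu. Weights of twisted exponential sums. *Math. Z.* 262 (2009); arXiv:math/0607164.

[FW] L. Fu, D. Wan. The exotic inverted Kloosterman sum. arXiv:2407.03599.

[HHPTZ] H. Hatami, P. Hatami, W. Pires, R. Tao, R. Zhao. Lower bound methods for sign-rank and their limitations. ECCC TR22-079.

[Lew] M. Lewko. A Szemerédi–Trotter theorem in arbitrary fields. arXiv:2609.27023.

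[MX] C. Miao, R. Xie. The Szemerédi–Trotter estimate in finite field with its applications. arXiv:2609.35190.

[PaSh] J. Pach, M. Sharir. Repeated angles in the plane and related problems. *J. Combin. Theory Ser. A* 59 (1992).

[PaSi] R. Paturi, J. Simon. Probabilistic communication complexity. *J. Comput. Syst. Sci.* 33 (1986).

[RS] M. Rudnev, I. D. Shkredov. On the restriction problem for discrete paraboloid in lower dimension. *Adv. Math.* 339 (2018); arXiv:1803.11035.

[Str] V. Strassen. Relative bilinear complexity and matrix multiplication. *J. Reine Angew. Math.* 375/376 (1987).

[Zha] G. Zhang. Sharp logarithmic-product bounds for list replicability of sign matrices. arXiv:2611.10408.
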